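\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,geometry,hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Small units are rare: escape of mass for shapes of unit lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov and Margulis asked how the shapes of unit lattices of totally real number fields are distributed. We show that, in the ordering by the shortest unit, all of the mass escapes to infinity at an exponential rate. We prove this for cubic fields, and for volume-weighted periodic tori in every degree $n\ge 3$. The main tool is a specialization theorem: in a one-parameter family of orders, almost every fibre has no small units except those of the family itself. It also shows that $100\%$ of $S_n$-fields of degree $3$, $4$ or $5$, ordered by discriminant $D$, have no nontrivial unit of logarithmic height below $(\log|D|)^{3/2-\epsilon}$.
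\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Taking logarithms turns the units of a number field into a Euclidean lattice, and the similarity class of this lattice is called the unit shape. Harron, Holmes and Vemulapalli \cite{HHV} asked which shapes occur, and found that a dihedral Galois group confines them to finitely many torus orbits. For totally real orders in general there is no constraint of this kind, since Dang, Gargava and Li \cite{DGL1,DGL2} have shown that the shapes are dense. This leaves the older question of Gromov and Margulis (see \cite{Rez} and \cite[\S1]{CRH}):

\begin{center}
\emph{How are the unit shapes of totally real fields of a given degree distributed?}
\end{center}

The answer depends on the ordering. The natural choices are arithmetic (by discriminant), geometric (by regulator) and dynamical (by shortest period, that is, by shortest unit). Our main results, Theorems \ref{t:cubic} and \ref{t:tori}, treat the dynamical ordering: the shapes leave every compact set. The geometric ordering in prime degree behaves in the opposite way (Proposition \ref{p:volume}).

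\subsection{Motivation}
Density is proved using special families in which a full system of units can be written down. Such families say nothing about a typical field. To understand a typical field one has to show that it does \emph{not} have unexpected small units.

In a field of degree $n$ with no proper subfield other than $\QQ$, the logarithmic height of a non-torsion unit is $\gg\log|D|$. The special families attain this bound, while the class number formula suggests that the truth is usually a power of $|D|$. Even for real quadratic fields, it was shown only recently, by Diao \cite{Diao}, that the bound is almost never attained up to a constant. We know of no such result in higher degree. We give a method that works in any degree, and also in families which already have some small units.

\subsection{Setup}
Let $K$ be a number field of degree $n\ge3$, with discriminant $D_K$ and embeddings $\sigma_1,\dots,\sigma_n$ into $\CC$. For a unit $u$ put
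\[
\Log u=(\log|\sigma_1(u)|,\dots,\log|\sigma_n(u)|),
\]
and call the Euclidean norm $\|\Log u\|$ the \emph{length} of $u$. For an order $\cO\subseteq K$ of unit rank $r$, let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of $\Log\cO^\times$. The shape of this lattice is a point of $\cS_r=\mathrm{GL}_r(\ZZ)\backslash\mathrm{GL}_r(\RR)/\mathrm{GO}_r(\RR)$. On any compact subset of $\cS_r$ the ratio $\lambda_2/\lambda_1$ is bounded. The \emph{systole} $\sys(\cO)$ is the least length of a unit $u\in\cO$ with $\QQ(u)=K$. For totally real $K$ of prime degree it equals $\lambda_1$. Invariants of $K$ are those of $\cO_K$.

A \emph{periodic torus} is a compact orbit of the diagonal group on $\mathrm{PGL}_n(\RR)/\mathrm{PGL}_n(\ZZ)$. Periodic tori correspond to isomorphism classes of triples consisting of a totally real field $K$ of degree $n$, a homothety class of lattices $I\subset K$, and an ordering of the embeddings \cite[\S4]{ELMV}. The periods of the torus form the lattice $\Log\cO_I^\times$, where $\cO_I=\{x\in K:xI\subseteq I\}$. The torus takes its shape, minima and systole from $\cO_I$, and its volume is normalized to be the regulator $\Reg(\cO_I)$. Only finitely many fields or tori have systole below a given bound.

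\subsection{Statement of results}
We start with $n=3$, where $\cS_2$ is the modular surface up to reflection.

\subsubsection{The cubic case}

\begin{theorem}\label{t:cubic}
For every $C\ge1$ there is $\delta>0$ such that, among the totally real cubic fields of systole at most $T$, the proportion with $\lambda_2\le CT$ is $O(e^{-\delta T})$. In particular, the proportion whose unit shape lies in a given compact subset of $\cS_2$ tends to $0$ exponentially fast.
\end{theorem}

The proof has four steps.
\begin{enumerate}
\item A field of systole at most $T$ is generated by a root $\theta$ of a polynomial $f$ with $f(0)=\pm1$. We move $f$ along the line $f(x)+sx$ and suppose that a second small unit $u_s$ exists for many integers $s$.
\item Siegel's lemma gives a polynomial $P(z)$, with coefficients in the family of rings, whose value at each such $s$ is $u_s$ times an algebraic integer with small conjugates.
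\item The rings in the family have no small irrational elements, so $P(s)$ is a rational multiple of $u_s$.
\item Taking norms shows that $u_s$ comes from a unit of the whole family. Up to scalars, these are the powers of $\theta$.
\end{enumerate}

The same argument applies to the ordering by discriminant.

\begin{theorem}\label{t:cubicdisc}
For every $\epsilon>0$ there is $c>0$ such that, whenever $\log X\le L\le(\log X)^{3/2-\epsilon}$,
\[
\#\{K\text{ cubic}:|D_K|\le X,\ \lambda_1\le L\}\ll X\exp\big(-c(\log X)^3/L^2\big).
\]
\end{theorem}

Taking $L=C\log X$ gives a power saving for units of any fixed polynomial height.

\subsubsection{Generalizing to all degrees}
We weight periodic tori by their volume, as in the counting and equidistribution theorems of Dang and Li \cite{DL}.

\begin{theorem}\label{t:tori}
For every $n\ge3$ and $C\ge1$ there is $\delta>0$ such that
\[
\sum_{\substack{\sys(F)\le T\\ \lambda_2(F)\le CT}}\vol(F)\ \ll\ e^{-\delta T}\sum_{\sys(F)\le T}\vol(F),
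\]
where $F$ runs over the periodic tori in $\mathrm{PGL}_n(\RR)/\mathrm{PGL}_n(\ZZ)$. In particular, the volume-weighted distribution of their shapes gives exponentially small mass to each compact subset of $\cS_{n-1}$.
\end{theorem}

Theorem \ref{t:cubicdisc} extends as follows. An integral binary form $F$ of degree $n$ defines a ring $R_F$ of rank $n$ \cite{Wood}, and $R_F$ is a maximal order for a positive proportion of forms \cite{BSW}.

\begin{theorem}\label{t:large}
Let $0<\epsilon\le1/2$.
\begin{enumerate}
\item Let $n\in\{3,4,5\}$. Ordered by $|D_K|$, $100\%$ of $S_n$-fields of degree $n$ satisfy $\lambda_1>(\log|D_K|)^{3/2-\epsilon}$, and hence $\Reg(K)\gg(\log|D_K|)^{(3/2-\epsilon)r}$.
\item Let $n\ge3$. There is $c>0$ such that, whenever $\log H\le L\le(\log H)^{3/2-\epsilon}$, the number of irreducible binary $n$-ic forms $F$ with coefficients bounded by $H$ and $\lambda_1(R_F)\le L$ is $O\big(H^{n+1}\exp(-c(\log H)^3/L^2)\big)$.
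\end{enumerate}
\end{theorem}

According to \cite[\S1]{CRH}, Margulis expected escape of mass in the ordering by volume. The next statement is much more elementary than the previous ones, but it shows that this expectation fails in prime degree.

\begin{proposition}\label{p:volume}
Let $n\ge3$ be prime. Order the totally real fields of degree $n$ by regulator, or the periodic tori by volume, counting each once. Then $100\%$ of the shapes lie in one compact subset of $\cS_{n-1}$.
\end{proposition}

Two things are not proved here. We do not determine the distribution of shapes in the ordering by discriminant, where equidistribution is conjectured. Also, for $n\ge4$ we prove escape of mass for tori and not for fields counted once each. The version for fields would follow from a power-saving bound for the number of our polynomials for which $[\cO_K:\ZZ[\theta]]$ has a large prime factor.

\subsubsection{Units in one-parameter families}
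The four theorems above come from one statement. A \emph{pencil} of rank $n$ is a commutative $\ZZ[z]$-algebra $\cR$ with a $\ZZ[z]$-basis $\omega_1=1,\omega_2,\dots,\omega_n$. Its fibres are the rings $\cR_s=\cR/(z-s)$ for $s\in\ZZ$. Given $\kappa,G\ge1$, put $Y=e^G$ and call $\cR$ \emph{$(\kappa,G)$-regular} if the following hold.
\begin{enumerate}
\item[(R1)] The structure constants of $\cR$ have degree at most $\kappa$.
\item[(R2)] There are $\ZZ[z]$-algebra maps $\sigma_1,\dots,\sigma_n$ from $\cR$ to the ring of functions holomorphic near the disc $|z|\le Y$. At each point of the disc, the matrix $\Phi=(\sigma_i(\omega_j))$ is invertible and has entries of absolute value at most $Y^\kappa$.
\item[(R3)] If $1\le s\le Y$ and $\xi\in\cR_s$ satisfies $|\sigma_i(\xi)|\le Y$ for all $i$, then $\xi\in\ZZ$.
\end{enumerate}
In (R3) and below, $\sigma_i$ also denotes the map $\cR_s\to\CC$ obtained by evaluating at $s$. An \emph{$m$-unit at $s$} is an invertible $u\in\cR_s\otimes\QQ$ such that $u$ and $u^{-1}$ are integral over $\ZZ$ and lie in $m^{-1}\cR_s$. For example, a unit of an order containing $\cR_s$ with index $m$ is an $m$-unit. We call $u$ \emph{sporadic} if it is not the value at $s$ of an element of $(\cR\otimes\QQ)^\times$.

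\begin{theorem}\label{t:pencil}
Fix $n$, $\kappa$ and $0<\epsilon\le1/2$. There are $c_0,G_0>0$ with the following property. Suppose that
\[
G\ge G_0,\qquad G\le L\le G^{3/2-\epsilon},\qquad W=\lfloor\exp(c_0G^3/L^2)\rfloor,\qquad 1\le m\le W.
\]
Then, in any $(\kappa,G)$-regular pencil of rank $n$, at most $W^{1-\epsilon/8}$ integers $s\in[1,W]$ carry a sporadic $m$-unit of length at most $L$.
\end{theorem}

\subsection{Overview of previous work}
\begin{itemize}
\item David and Shapira \cite{DS} conjectured that unit shapes of totally real cubic orders are dense. Corso and Rodriguez Hertz \cite{CRH} proved unboundedness, and Dang, Gargava and Li proved density, first for $n=3$ \cite{DGL1} and then in all degrees \cite{DGL2}. These results concern the closure of the set of shapes rather than its distribution.

\item Dang and Li \cite{DL} count periodic tori by their regular periods, and Oh \cite{Oh} finds the growth rate of totally real units in a given direction. We use only crude forms of these counts, which we prove directly.

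\item Einsiedler, Lindenstrauss, Michel and Venkatesh \cite[Corollary 4.6]{ELMV} show, for prime $n$, that the logarithm of the number of tori of volume at most $x$ has order $x^{1/(n-1)}$. Proposition \ref{p:volume} rests on the same count.

\item For Pell's equation, Hooley \cite{Hoo} began the statistical study of the fundamental solution $\varepsilon_D$. Reuss \cite{Reu}, improving on Fouvry and Jouve, showed that $\varepsilon_D>D^{3-\epsilon}$ for almost all $D$.

\item The closest earlier work is that of Diao \cite{Diao}. He proves that $\varepsilon_D$ exceeds any fixed power of $D$ for almost all $D$, and that the class numbers with $D\le X$ sum to $O(X^{3/2}(\log\log X)^{1/2}(\log X)^{-3/2})$. So the exponent $3/2$ already appears there in degree $2$, and we claim nothing new in that degree. His proof uses the approximate determinant method and factorization in quadratic fields.

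\item Our auxiliary function is in the tradition of Thue and Siegel. Interpolating good approximations by a rational function on a short interval is an idea from the study of rational points near curves; see Huxley \cite{Hux}.
\end{itemize}

\section{Preliminaries}

We use Siegel's lemma in the following form \cite[Lemma 2.9.1]{BG}. A system of $M$ homogeneous linear equations in $N>M$ unknowns, with integer coefficients bounded by $Q\ge1$, has a nonzero integer solution bounded by $(NQ)^{M/(N-M)}$.

By Northcott's theorem, nonzero vectors $\Log u$ in degree $n$ have length $\gg_n1$. Hence regulators are $\gg_n1$, and an order has $O_n(T^{n-1})$ units of length at most $T$ when $T\ge1$.

The first lemma is uniform in the coefficients of the polynomial.

\begin{lemma}\label{l:smooth}
Let $\nu\in\ZZ[z]$ have degree $d\ge1$, let $\mathcal P$ be a set of $k$ primes, and let $0<\beta\le1/2$ and $W\ge4$. The number of integers $t\in[1,W]$ such that $\nu(t)$ is nonzero and has all its prime factors in $\mathcal P$ is at most
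\[
8d(k+1)\,W^{1-\beta/2}\exp(4k^\beta/\beta).
\]
\end{lemma}

\begin{proof}
We may assume that $\nu$ is primitive. Put $Z=W^{1/2}$, and discard the at most $3dZ$ integers lying within distance $Z$ of a complex root. The others satisfy $|\nu(t)|\ge Z^d$.

For $p\in\mathcal P$, list the roots $\alpha_1,\dots,\alpha_d$ of $\nu$ in $\overline{\QQ}_p$. Gauss's lemma gives $|\nu(t)|_p=\prod_{|\alpha_j|_p\le1}|t-\alpha_j|_p$. Let $a_{j,p}\in\ZZ_p$ be a point closest to $\alpha_j$. Then $|t-a_{j,p}|_p\le\min(1,|t-\alpha_j|_p)$, so each remaining $t$ that we count satisfies
\[
Z^d\le|\nu(t)|=\prod_{p\in\mathcal P}|\nu(t)|_p^{-1}\le\prod_{j=1}^d\prod_{p\in\mathcal P}|t-a_{j,p}|_p^{-1}.
\]
So for some $j$ there is an integer $q\ge Z$, composed of primes in $\mathcal P$, such that $t$ lies in the class modulo $q$ determined by $(a_{j,p})_p$. If $q$ is minimal, then either $q$ is prime or $q<Z^2=W$. For each $j$, the first case accounts for at most $2kZ$ values of $t$, and the second for at most
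\[
\sum_{q\ge Z}\frac{2W}{q}\le 2WZ^{-\beta}\prod_{p\in\mathcal P}(1-p^{\beta-1})^{-1}\le2W^{1-\beta/2}\exp(4k^\beta/\beta).\qedhere
\]
\end{proof}

Next let $f\in\ZZ[x]$ be monic, irreducible and totally real of degree $n$, with root $\theta$. Put $K=\QQ(\theta)$ and $R=\ZZ[\theta]$, and write $[\cO_K:R]=\prod_pp^{e_p}$. A subscript $p$ on a ring or lattice denotes $\otimes\ZZ_p$. Define
\[
\mu(f)=\sum_{[I]}\Reg(\cO_I),
\]
where the sum is over homothety classes of $R$-stable lattices in $K$.

\begin{lemma}\label{l:mass}
For every $\epsilon>0$ we have $|\disc f|^{1/2-\epsilon}\ll_{n,\epsilon}\mu(f)\ll_{n,\epsilon}|\disc f|^{1/2+\epsilon}$. The classes for which $I_p$ is not free over $R_p$ contribute $O_{n,e_p}(\mu(f)/p)$.
\end{lemma}

\begin{proof}
The classes everywhere locally homothetic to $I$ form a torsor under $\mathrm{Pic}(\cO_I)$. By Dedekind's formula, their regulators add up to $h_K\Reg(K)\prod_p[\cO_{K,p}^\times:\cO_{I,p}^\times]$. Therefore
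\[
\mu(f)=h_K\Reg(K)\prod_p\mu_p,\qquad \mu_p=\sum_{[I_p]}[\cO_{K,p}^\times:\cO_{I,p}^\times],
\]
and imposing a condition at $p$ only restricts the sum $\mu_p$.

This sum is an orbital integral. Yun \cite[Theorem 1.5]{Yun} bounds it above and below by monic polynomials in $p$ of degree $e_p$ with nonnegative coefficients. His upper bound is a power of $p$ times at most $n$ factors, and each factor is a sum of monomials indexed by partitions of size at most $e_p$, each partition being used at most twice. Hence
\[
p^{e_p}\le\mu_p\le p^{e_p}\big(1+\exp(O_n(\sqrt{e_p}))/p\big),
\]
and $\mu_p=1$ if $e_p=0$. The first assertion now follows from the Brauer--Siegel theorem and $\disc f=[\cO_K:R]^2D_K$. For the second, note that the free class contributes $[\cO_{K,p}^\times:R_p^\times]\ge p^{e_p}(1-1/p)^n$ to $\mu_p$.
\end{proof}

\section{Proof of Theorem \ref{t:pencil}}

\subsection{Sketch of the proof of Theorem \ref{t:pencil}}
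We first restrict to units $u_s$ with nearly equal logarithmic embeddings. We then form a rational function whose residues are multiples of some of the $u_s$, and which vanishes to high order at infinity. By Cauchy's formula its conjugates are very close to their polar parts, so they have about the size of the conjugates of the $u_s$. Condition (R3) turns this estimate into exact proportionality, and Lemma \ref{l:smooth} finishes the argument.

Throughout, $G$ is large in terms of $n,\kappa,\epsilon$. We will take $c_0\le1/2$, so that
\begin{equation}\label{e:W}
G^{2\epsilon}\ll\log W\le G/2.
\end{equation}

\subsection{Step (1): units of nearly equal size}
Cover $[-L,L]^n$ by at most $G^n$ cubes of side $G/10$. Fix one cube, and let $S$ be the set of $s\in[1,W]$ carrying a sporadic $m$-unit $u_s$ of length at most $L$ with $\Log u_s$ in that cube. By \eqref{e:W} it suffices to prove that $|S|\le W^{1-\epsilon/7}$. For $s,t\in S$ we have
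\begin{equation}\label{e:ratio}
|\sigma_i(u_s)/\sigma_i(u_t)|\le Y^{1/10}.
\end{equation}

Let $v_s\in\ZZ^n$ be the coordinate vector of $mu_s$. We also regard $v_s$ as the element $\sum_jv_{s,j}\omega_j$ of $\cR$. Since $\det\Phi(s)^2=\disc\cR_s$ is a nonzero integer, Cramer's rule and (R2) give $A=A(n,\kappa)\ge1$ such that
\begin{equation}\label{e:v}
|v_{s,j}|\le e^{AL},\qquad |\sigma_i(v_s)(z)|\le e^{AL}\quad\text{for }|z|\le Y.
\end{equation}

\subsection{Step (2): the auxiliary function}
Put
\[
B=20n(2A+9)^2,\qquad c_0=\frac1{8B},\qquad J=\lceil(2A+8)L/G\rceil,\qquad N=\lceil BL^2/G^2\rceil.
\]
These choices give
\begin{equation}\label{e:par}
2nJ\le N\le2BG^{1-2\epsilon},\qquad (W/Y)^J\le e^{-(A+4)L},\qquad W^{N+2}\le Y^{1/2}.
\end{equation}
If $|S|<N$ we are done. Otherwise choose $S_0\subseteq S$ with $N$ elements, and consider the equations
\begin{equation}\label{e:moments}
\sum_{s\in S_0}b_s\,s^j\,v_s=0\qquad(0\le j<J).
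\end{equation}
These are $nJ$ equations in the $N$ unknowns $b_s$, with integer coefficients at most $W^Je^{AL}\le e^{(2A+5)L}$. By Siegel's lemma there is a nonzero integer solution with
\[
|b_s|\le\exp\big((2A+6)L\cdot2nJ/N\big)\le Y^{1/10}.
\]
Define
\[
U(z)=\sum_{s\in S_0}\frac{b_sv_s}{z-s},\qquad P(z)=U(z)\prod_{s\in S_0}(z-s).
\]
Then $P\in\cR$, its coordinates have degree less than $N$, and $P\ne0$ because $U$ has a pole.

\subsection{Step (3): $P(t)$ is proportional to $u_t$}
We claim that $P(t)\in\QQ u_t$ for every $t\in S$. This is clear for $t\in S_0$, so suppose $t\notin S_0$.

Since $\frac1{z-s}=\sum_{j<J}\frac{s^j}{z^{j+1}}+\frac{(s/z)^J}{z-s}$, the equations \eqref{e:moments} give
\[
U(z)=\sum_{s\in S_0}\frac{b_sv_s\,(s/z)^J}{z-s}.
\]
By \eqref{e:v} and \eqref{e:par}, on the circle $|z|=Y$ we therefore have
\[
|\sigma_i(U)(z)|\le NY^{1/10}e^{AL}(W/Y)^J\cdot\frac2Y\le e^{-4L}.
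\]
Inside the circle, $\sigma_i(U)$ is holomorphic apart from at most simple poles at the points $s\in S_0$, with residues $b_sm\,\sigma_i(u_s)$. Integrating $\sigma_i(U)(z)/(z-t)$ around the circle gives
\[
\Big|\sigma_i(U)(t)-\sum_{s\in S_0}\frac{b_sm\,\sigma_i(u_s)}{t-s}\Big|\le2e^{-4L}.
\]
Now $\xi=mu_t^{-1}P(t)$ lies in $\cR_t$. Using \eqref{e:ratio}, \eqref{e:par} and $|\sigma_i(u_t)|\ge e^{-L}$, we obtain
\[
|\sigma_i(\xi)|\le mW^N\big(NmY^{1/5}+2e^{-3L}\big)\le2NY^{7/10}\le Y.
\]
By (R3), $\xi\in\ZZ$. This proves the claim.

\subsection{Step (4): taking norms}
Write $P=gP_0$, where $g\in\ZZ[z]$ is the greatest common divisor of the coordinates of $P$. The coordinates $p_1,\dots,p_n$ of $P_0$ have no common complex root. The coefficients of $P$ are $e^{O(L)}$, and by Gelfond's inequality \cite[Lemma 1.6.11]{BG} so are those of the $p_i$.

The ideal $(p_1,\dots,p_n)$ of $\ZZ[z]$ contains a nonzero integer $M$ with $\log|M|\ll NL$. This is clear if all the $p_i$ are constant. Otherwise choose a nonconstant $p_j$. For some integer $0\le a\le nN$, the polynomial $\sum_ia^{i-1}p_i$ has no root in common with $p_j$, and we take $M$ to be the resultant of these two polynomials. As $NL\ll G^{5/2}$, the integer $mM$ has at most $G^3$ prime factors.

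Let $t\in S$ satisfy $g(t)\ne0$. This excludes fewer than $N$ elements, so such a $t$ exists. By Step (3), $P_0(t)=y_tu_t$ with $y_t\in\QQ^\times$. Since $y_t=P_0(t)u_t^{-1}$ is integral, it lies in $\ZZ$. The equation $mP_0(t)=y_tv_t$ shows that $y_t$ divides every $mp_i(t)$, and hence divides $mM$.

Let $\nu=\Nm_{\cR/\ZZ[z]}(P_0)$. By (R1), $\deg\nu\le n(N+\kappa)\le G$, and we have $\nu(t)=\pm y_t^n$. If $\nu$ were constant, then $P_0/y_t$ would be a unit of $\cR\otimes\QQ$ with value $u_t$ at $t$, contrary to the assumption that $u_t$ is sporadic. So $\nu$ is nonconstant, and $\nu(t)$ is composed of primes dividing $mM$. Lemma \ref{l:smooth} with $\beta=\epsilon/3$ gives
\[
|S|\le N+8G(G^3+1)\,W^{1-\epsilon/6}\exp(12G^\epsilon/\epsilon).
\]
By \eqref{e:W} this is at most $W^{1-\epsilon/7}$, which proves Theorem \ref{t:pencil}.\qed

\section{Proof of Theorem \ref{t:cubicdisc} and Theorem \ref{t:large}}

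\subsection{Homogeneous families}
Consider rings $R_v$, indexed by $v\in\ZZ^k$, with basis $1,\omega_2,\dots,\omega_n$ and multiplication
\[
\omega_i\omega_j=c_{ij}^1(v)+\sum_{l\ge2}c_{ij}^l(v)\,\omega_l.
\]
We call this a \emph{homogeneous family of weight $b\ge1$} if the $c_{ij}^1$ are integral forms of degree $2b$, the other $c_{ij}^l$ are integral forms of degree $b$, and $R_w$ is a domain for some $w$. The discriminant $\Delta(v)$ of $R_v$ is then a nonzero form of degree $d=2b(n-1)$.

Binary $n$-ic forms give such a family with $(k,b)=(n+1,1)$ \cite{Wood}. Bhargava's parametrizations of quartic and quintic rings \cite{B3,B4} give families with $(k,b)=(12,2)$ and $(40,5)$. Write $|v|$ for the sup norm.

\begin{proposition}\label{p:hom}
Fix a homogeneous family and $0<\epsilon\le1/2$. There is $c>0$ such that, whenever $\log H\le L\le(\log H)^{3/2-\epsilon}$, the number of $v$ with $|v|\le H$ for which $R_v$ is a domain with a unit $u\ne\pm1$ of length at most $L$ is
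\[
O\big(H^k\exp(-c(\log H)^3/L^2)\big).
\]
\end{proposition}

\begin{proof}
Let $H$ be large and put $Y=e^G=H^{1/4}$. Suppose that
\begin{equation}\label{e:good}
|v|\le2H,\qquad|\Delta(v)|\ge\tfrac12H^{d-1/4}.
\end{equation}
We show that the pencil $\cR=R_{v+zw}$ is $(4b+1,G)$-regular. Condition (R1) is clear. For $|z|\le2Y$ we have $\Delta(v+zw)=\Delta(v)+O(H^{d-3/4})$, which is $\gg H^{d-1/4}$ in absolute value. So the associated covering of this disc is unramified, hence trivial, and its sheets give the maps $\sigma_i$. The multiplication table gives $\sigma_i(\omega_j)\ll H^b$, which proves (R2). If $\xi=\sum x_j\omega_j\in\cR_s$ has all conjugates at most $Y$, then for $j\ge2$ Cramer's rule gives
\[
x_j\ll YH^{b(n-2)}H^{-d/2+1/8}=H^{3/8-b}.
\]
So $x_j=0$, which proves (R3).

Next, $(\cR\otimes\QQ)^\times=\QQ^\times$. Indeed, let $P=\sum p_j(z)\omega_j$ be nonzero, and let $h$ be the largest of $\deg p_1$ and the numbers $b+\deg p_j$ with $j\ge2$. The elements $z^{-b}\omega_j$ with $j\geq 2$ obey the multiplication table of $R_{w+v/z}$. So as $z\to\infty$, the element $z^{-h}P$ tends to a nonzero element of the field $R_w\otimes\QQ$. It follows that $\Nm(P)$ has degree $nh$. If $P$ is a unit then $h=0$ and $P\in\QQ$. Thus every unit $u\ne\pm1$ of a fibre is sporadic.

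Only $O(H^{k-1/(4d)})$ vectors $v'$ with $|v'|\le H$ have $|\Delta(v')|<H^{d-1/4}$. To see this, change variables so that the coefficient of $v_1^d$ in $\Delta$ is nonzero, and fix the other coordinates. Let $\mathcal E$ be the set of remaining vectors counted in the proposition. Apply Theorem \ref{t:pencil} with $m=1$ and with $\epsilon/2$ in place of $\epsilon$. For $v'\in\mathcal E$ and $1\le s\le W$, the vector $v=v'-sw$ satisfies \eqref{e:good}, and its pencil has a sporadic unit of length at most $L$ at $s$. Counting the pairs $(v,s)$ gives $W|\mathcal E|\ll H^kW^{1-\epsilon/16}$.
\end{proof}

Applied to binary forms, this is part (2) of Theorem \ref{t:large}.

\subsection{Proof of Theorem \ref{t:cubicdisc}}
Let $K$ be cubic with $|D_K|\le X$. Take a reduced basis $1,\alpha,\beta$ of $\cO_K$. Writing $|\cdot|$ for the largest absolute value of a conjugate, we have $|\alpha|\le|\beta|$ and $|\alpha||\beta|\asymp|D_K|^{1/2}$. Put $t^2=|\beta|/|\alpha|$. Then $\cO_K\cong R_F$ for the index form
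\[
F(x,y)=D_K^{-1/2}\prod_{i<j}(\sigma_i-\sigma_j)(x\alpha+y\beta).
\]
The coefficient of $x^{3-i}y^i$ in $F$ is $O(X^{1/4}t^{2i-3})$, and the coefficient of $x^3$ is nonzero. For $t$ in a dyadic range, there are $O(X)$ forms with these properties. Each field supplies at least $t^2$ of them, namely $F(x+jy,y)$ for $0\le j\le t^2$. So $O(X/\Theta^2)$ fields have $t>\Theta$.

The other fields come from forms of height at most $H\asymp X^{1/4}\Theta^3$. Take $\Theta=\exp(c'(\log X)^3/L^2)$ with $c'\le1/5$, so that $X^{1/4}\le H\le X$. Proposition \ref{p:hom}, applied with a smaller $\epsilon$, bounds the number of these fields with $\lambda_1\le L$ by
\[
O\big(X\Theta^{12}\exp(-c''(\log X)^3/L^2)\big),
\]
where $c''>0$ does not depend on $c'$. Now choose $c'$ small.\qed

\subsection{Proof of Theorem \ref{t:large}(1)}
The number of $S_n$-fields with $|D_K|\le X$ is asymptotic to a positive multiple of $X$ \cite{DH,B5,B6}. So the case $n=3$ follows from Theorem \ref{t:cubicdisc}.

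For $n=4,5$ we have $d=k$, and every maximal order is some $R_v$. Bhargava \cite{B5,B6} constructs a region $\mathcal F\subset\RR^k$ of finite volume, a weighted fundamental domain for the vectors with $0<|\Delta|\le1$. He proves that the number of lattice points of $X^{1/k}\mathcal F$ giving orders in $S_n$-fields is asymptotic to $\vol(\mathcal F)X$.

We now truncate, as in \cite{BH}. Given $\eta>0$, choose $Q$ so that the part of $\mathcal F$ with $|v|>Q$ has volume less than $\eta$. By Davenport's lemma and Hilbert irreducibility, the same asymptotic holds for the bounded part of $\mathcal F$, with its own volume. Subtracting, all but $O(\eta X)+o(X)$ of the fields satisfy $\cO_K\cong R_v$ with $|v|\le QX^{1/k}$. By Proposition \ref{p:hom}, only $o(X)$ of these have $\lambda_1\le(\log X)^{3/2-\epsilon}$. Let $\eta\to0$. The bound for the regulator follows from Minkowski's theorem.\qed

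\section{Proof of Theorem \ref{t:cubic} and Theorem \ref{t:tori}}

Fix $n\ge3$ and $C\ge1$, and let $T$ be large. Put
\[
\rho=\Big(\frac{n+1-2i}2\Big)_{i=1}^n,\qquad\tau=T/\|\rho\|,\qquad H=e^\tau,\qquad V=e^{\|\rho\|T}=H^{\|\rho\|^2}.
\]
A \emph{unit polynomial} is $f=\sum_{k=0}^na_kx^{n-k}\in\ZZ[x]$ with $a_0=1$ and $a_n=\pm1$. Order its roots so that $|\theta_1|\ge\dots\ge|\theta_n|$, and put $\ell(f)=(\log|\theta_i|)_i$. Let $\cU_T$ be the set of irreducible, totally real unit polynomials with $\|\ell(f)\|\le T$. For $f\in\cU_T$ we write $\theta$ for a root and $K=\QQ(\theta)$.

\subsection{Step (1): counting unit polynomials}
For $\ell=\ell(f)$ we have $|a_k|\ll e^{\ell_1+\dots+\ell_k}$, and these exponents are nonnegative with sum $\langle\rho,\ell\rangle$. So $O(e^{\langle\rho,\ell\rangle})$ polynomials have $\ell(f)$ within distance $1$ of a given $\ell$. Similarly $|\disc f|\ll e^{2\langle\rho,\ell(f)\rangle}$. Hence
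\begin{equation}\label{e:upper}
|\cU_T|\ll T^nV,\qquad|\disc f|\ll V^2\quad\text{for }f\in\cU_T.
\end{equation}

Call positive reals $A_0,\dots,A_n$ \emph{steep} if
\[
A_0=A_n=1,\qquad\prod_kA_k\le2V,\qquad A_k^2\ge H^{3/5}A_{k-1}A_{k+1}\quad(0<k<n).
\]
By concavity, $A_k\ge H^{3/5}$ for $0<k<n$. The corresponding \emph{steep box} is the set of unit polynomials with $A_k\le|a_k|\le2A_k$. For any complex polynomial with $|a_k|\asymp A_k$, Rouch\'e's theorem gives
\begin{equation}\label{e:roots}
|\theta_k|\asymp A_k/A_{k-1}\qquad(1\le k\le n).
\end{equation}
In particular its roots have distinct absolute values, and they are real if the polynomial is real.

If $f\in\cU_T$ and $\|\ell(f)-\tau\rho\|>\tau/4$, then expanding the square gives $\langle\rho,\ell(f)\rangle<\log V-\tau/32$. There are $O(T^nVH^{-1/32})$ such $f$. For all other $f\in\cU_T$ we have $\ell_k-\ell_{k+1}\ge0.64\,\tau$, so that $|a_k|=(1+o(1))e^{\ell_1+\dots+\ell_k}$. These polynomials lie in $O(T^{n-1})$ steep boxes, with each $A_k$ a power of $2$.

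We also need a lower bound. For each $\epsilon>0$,
\begin{equation}\label{e:lower}
\cU_T\text{ contains }\gg V^{1-\epsilon}\text{ polynomials with }|\disc f|\gg V^{2-2\epsilon}.
\end{equation}
To see this, choose $\ell^0$ close to $\rho$, with coordinate sum $0$, with $\|\ell^0\|<\|\rho\|$, and with no vanishing proper subsum. Take $A_k=H^{\ell_1^0+\dots+\ell_k^0}$. By \eqref{e:roots}, each $f$ in this steep box is totally real, has $\ell(f)=\tau\ell^0+O(1)$, and has $|\disc f|\asymp\prod A_k^2$. It is irreducible because no proper subproduct of its roots is $\pm1$.

\subsection{Step (2): excluding a second small unit}

\begin{proposition}\label{p:second}
There are $\eta,\delta>0$ such that, with $Z=H^\eta$, all but $O(VH^{-\delta})$ polynomials $f\in\cU_T$ lie in one of the steep boxes above and satisfy the following.
\begin{enumerate}
\item[(a)] If $\cO\supseteq\ZZ[\theta]$ is an order with $[\cO:\ZZ[\theta]]\le Z$, then $\lambda_2(\cO)>CT$.
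\item[(b)] The part of $[\cO_K:\ZZ[\theta]]$ composed of primes $p\le Z$ is at most $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Step (1) it suffices to treat one steep box. Put $Y=e^G=H^{1/4}$.

(a) Let $f_0=f-sx$, with $f$ in the box and $1\le s\le Y$. There are $O(V)$ possibilities for $f_0$. Consider the pencil
\[
\cR=\ZZ[z,x]/(f_0(x)+zx)
\]
with basis $1,x,\dots,x^{n-1}$. Since $f_0(0)=\pm1$, we have $\cR\cong\ZZ[x,x^{-1}]$, so $(\cR\otimes\QQ)^\times=\QQ^\times x^\ZZ$. Thus every unit outside $\pm\theta^\ZZ$ is sporadic.

We check that $\cR$ is $(\kappa,G)$-regular for some $\kappa=\kappa(n)$. Condition (R1) is clear. For $|z|\le2Y$, the coefficients of $f_0+zx$ are $\asymp A_k$. By \eqref{e:roots} its roots are simple, holomorphic in $z$, and $O(V)$. This gives (R2).

For (R3), let $a_k$ denote the coefficients of the polynomial defining the fibre, and use the basis consisting of $1$ and
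\[
\phi_k=x^k+a_1x^{k-1}+\dots+a_{k-1}x=-(a_k+a_{k+1}x^{-1}+\dots+a_nx^{k-n})\qquad(0<k<n).
\]
By \eqref{e:roots}, the first expression gives $\sigma_i(\phi_k)/a_k=O(H^{-3/5})$ for $i>k$. The second gives $\sigma_i(\phi_k)/a_k=-1+O(H^{-3/5})$ for $i\le k$. So the matrix of conjugates of $1,\phi_1/a_1,\dots,\phi_{n-1}/a_{n-1}$ tends to a fixed invertible matrix. If $y_0+\sum y_k\phi_k$ has all conjugates at most $Y$, it follows that $y_ka_k\ll Y$ for $k\geq 1$. As $|a_k|\gg H^{3/5}$, these $y_k$ vanish.

Apply Theorem \ref{t:pencil} with $L=CT$ and $\epsilon=1/4$. Here $L/G$ is constant, so $W$ is a fixed power of $H$, up to rounding. Choose $\eta$ so that $Z\le W^{1/64}$ and $Z^4\le H^{3/5}$. If $f$ violates (a), then for some $m\le Z$ it has an $m$-unit of length at most $L$ outside $\pm\theta^\ZZ$. Counting the pairs $(f_0,s)$ with $1\le s\le W$, the number of such $f$ is
\[
\ll W^{-1}\cdot V\cdot Z\cdot W^{31/32}\le VW^{-1/64}.
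\]

(b) If (b) fails, the index has a divisor $q$ with $Z<q\le Z^2$, and $q^2\mid\disc f$. Fix $a_n=\pm1$ and view $\disc f$ as a polynomial $\Delta$ in $a_1,\dots,a_{n-1}$. Let $\varrho(q^2)$ be the density of its zeros modulo $q^2$. The sides of the box are at least $Z^4\ge q^2$, so the number of failures is $\ll V\sum_{q>Z}\varrho(q^2)$.

The polynomial $\Delta$ is squarefree. Indeed, the general discriminant is squarefree, and rescaling $x$ gives an \'etale map from $\mathbf G_m\times\{a_n=\pm1\}$ to $\{a_n\ne0\}$ which pulls it back to $\Delta$ times a unit. Hence $\varrho(p^2)\ll p^{-2}$. Also, $\Delta$ has degree $n$ in $a_{n-1}$, with leading coefficient $\pm(n-1)^{n-1}$, so $\varrho(p^{2j})\ll p^{-2j/n}$. Together these bounds give
\[
\sum_q\varrho(q^2)\,q^{1/(2n)}=\prod_p\big(1+O(p^{-3/2})\big)<\infty.
\]
So (b) fails for $O(VZ^{-1/(2n)})$ polynomials.
\end{proof}

\subsection{Step (3): proof of Theorem \ref{t:tori}}
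Each torus of systole at most $T$ arises from some $f\in\cU_T$, a class of $\ZZ[\theta]$-stable lattices $I$, and one of $n!$ orderings. Conversely, each pair $(f,[I])$ gives such a torus together with a unit of length at most $T$, and a torus has $O(T^{n-1})$ such units. By \eqref{e:lower} and Lemma \ref{l:mass}, for every $\epsilon>0$,
\begin{equation}\label{e:total}
\sum_{\sys(F)\le T}\vol(F)\gg T^{1-n}\sum_{f\in\cU_T}\mu(f)\gg V^{2-\epsilon}.
\end{equation}

Now consider the tori with $\lambda_2\le CT$. By \eqref{e:upper} and Lemma \ref{l:mass}, the exceptional polynomials of Proposition \ref{p:second} contribute $O(V^{2+\epsilon}H^{-\delta})$.

For any other $f$, part (a) forces $[\cO_I:\ZZ[\theta]]>Z$. By part (b), this index has a prime factor $p>Z$. Then $I_p$ is not free over $\ZZ_p[\theta]$, since its multiplier ring is larger. As $[\cO_K:\ZZ[\theta]]\ll V$ is bounded by a fixed power of $Z$, there are $O(1)$ primes $p>Z$ with $e_p>0$, and each has $e_p=O(1)$. By Lemma \ref{l:mass}, these tori contribute
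\[
\ll Z^{-1}\sum_{f\in\cU_T}\mu(f)\ll V^{2+\epsilon}Z^{-1}.
\]
Comparing both contributions with \eqref{e:total}, for small $\epsilon$, proves the theorem.\qed

\subsection{Step (4): proof of Theorem \ref{t:cubic}}
Here $n=3$, $T=\sqrt2\,\tau$ and $V=H^2$. By \eqref{e:lower}, there are $\gg H^{2-\epsilon}$ totally real cubic fields of systole at most $T$. Suppose that such a field has $\lambda_2\le CT$, and choose $f\in\cU_T$ defining it. Outside the exceptions of Proposition \ref{p:second}, $f$ lies in a steep box and $[\cO_K:\ZZ[\theta]]$ has a prime factor $p>Z$. It remains to show that this happens for $O(H^{2-\delta'})$ fields, for some $\delta'>0$.

By Theorem \ref{t:cubicdisc} with $L=\log X$, there is an absolute constant $0<c<1$ such that $O(X^{1-c})$ cubic fields have $|D_K|\le X$ and $\lambda_1\le\log X$. Put $\gamma=c/2$.

\medskip
\noindent\textbf{Case 1: $p>H^{1-\gamma}$.} By \eqref{e:upper}, $|D_K|\le X$ for some $X\asymp H^{2+2\gamma}$, and $\lambda_1\le T\le\log X$. So there are $O(H^{2-c})$ such fields.

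\medskip
\noindent\textbf{Case 2: $Z<p\le H^{1-\gamma}$.} The prime square $p^2$ divides
\[
\Delta=a_1^2a_2^2-4a_2^3-4a_1^3a_3+18a_1a_2a_3-27.
\]
Let $A\le A'$ be the numbers $A_1,A_2$ in increasing order. Then $AA'\ll H^2$, $A\ll H$ and $A'\ll H^{7/5}$. Fix $a_3$ and the coefficient of size $A$. Then $\Delta$ is a cubic in the other coefficient, with leading coefficient $\pm4$. Since $\Delta$ is squarefree, the discriminant of this cubic is a nonzero polynomial in the coefficient of size $A$.

If $p$ does not divide this discriminant, the cubic has at most three roots modulo $p^2$. The discriminant is divisible by $p$ for $O(A/p+1)$ choices, and then the cubic has at most three roots modulo $p$. So the box contains
\[
\ll A\Big(\frac{A'}{p^2}+1\Big)+\Big(\frac Ap+1\Big)\Big(\frac{A'}p+1\Big)
\]
polynomials with $p^2\mid\Delta$. Summing over $p$ and over the boxes gives
\[
O\big(T^2(H^2/Z+H^{2-\gamma}+H^{7/5}\log H)\big),
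\]
which completes the proof.\qed

\section{Proof of Proposition \ref{p:volume}}

We first construct many fields of small regulator, following Ankeny, Brauer and Chowla \cite{ABC}. For large $t$ let
\[
f_t(x)=(x-t)\prod_{i=1}^{n-1}(x-i)-1.
\]
Its roots are real, with $|\theta_i-i|\asymp1/t$ for $i<n$ and $\theta_n\sim t$. It is irreducible, because a nonconstant monic factor not vanishing at $\theta_n$ would take a nonzero value of size $O(1/t)$ at some $i$.

The elements $\theta-i$, for $i<n$, are units. In the standard basis of $\RR^n$ we have $\Log(\theta-i)=(\mathbf e_n-\mathbf e_i)\log t+O(1)$. They are therefore independent, and the regulator is $O((\log t)^{n-1})$. Since $\theta-1$ determines $t$, a field occurs for $O((\log t_0)^{n-1})$ values $t\le t_0$. So for some $c>0$ and all large $x$, at least $\exp(cx^{1/(n-1)})$ fields have regulator at most $x$. Each of them gives a torus of volume at most $x$.

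On the other hand, regulators are bounded below, so \eqref{e:upper} and Lemma \ref{l:mass} show that there are at most $e^{O(T)}$ tori or fields of systole at most $T$. Since $n$ is prime, the systole is $\lambda_1$. Hence at most $\exp(O(\epsilon x^{1/(n-1)}))$ tori or fields have $\Reg\le x$ and $\lambda_1<\epsilon\Reg^{1/(n-1)}$. For a small fixed $\epsilon$ this is a vanishing proportion. By Mahler's criterion, the remaining shapes lie in a compact set.\qed

\end{document}
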